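\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\title[Savin's theorem with a contact angle]{Savin's theorem for phase transitions with a contact angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study minimizers of the Allen-Cahn energy with a boundary contact energy, in the regime of partial wetting. In every dimension, a minimizer in a half-space which blows down to a flat wedge is shown to be a copy of one fixed two-dimensional profile. As applications, for every contact angle we classify all bounded minimizers in dimension $n\leq4$, and we prove the half-space analogue of De Giorgi's conjecture, under the usual limit condition, for $n\leq5$. For angles close to $\pi/2$ these bounds become $7$ and $8$. In curved containers, we show that diffuse contact lines converge in $C^{1}$ near regular points of the limit.
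\end{abstract}
\maketitle
2020 {\bf MSC.} 35J61, 35B53, 49Q20, 76B45.

\section{Introduction}
When two fluid phases meet a solid wall, their interface hits the wall at an angle fixed by Young's law. Cahn \cite{C77} modelled this by adding a wall term to the van der Waals energy. Modica \cite{M87} proved that the resulting functional converges to the capillary energy as the thickness of the interface tends to zero.

Away from the wall, the structure of minimizers is well understood. Caffarelli-C\'ordoba \cite{CC95} proved uniform convergence of the level sets. Savin \cite{S09} proved that an entire minimizer with a flat blow-down is one-dimensional, and Wang \cite{W17} gave a second proof. Savin's theorem classifies the minimizers in $\R^{n}$ for $n\leq7$. It also yields De Giorgi's conjecture for $n\leq8$ when the solution tends to $\pm1$ along the direction of monotonicity. For $n=2,3$ the conjecture is due to Ghoussoub-Gui \cite{GG98} and Ambrosio-Cabr\'e \cite{AC00}, and it fails for $n\geq9$ by del Pino-Kowalczyk-Wei \cite{DKW11}. The limit condition has recently been removed in \cite{O26}.

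For sharp interfaces there is also a regularity theory at the wall, due to Taylor \cite{T77}, De Philippis-Maggi \cite{DM15} and Chodosh-Edelen-Li \cite{CEL24}. Singular minimizing capillary cones in higher dimensions were constructed by Firester-Tsiamis-Wang \cite{FTW26}.

Much less is known about the diffuse interface at the wall. Kagaya-Tonegawa \cite{KT18} obtained Young's law for the limit in a varifold sense, and Li-Parise-Sarnataro \cite{LPS24} studied the limit under the Neumann condition. Abels-Moser \cite{AM22} used asymptotic expansions for the gradient flow in the plane, with angles close to $\pi/2$. Layer solutions with a wall term but no bulk potential were studied by Cabr\'e-Sol\`a-Morales \cite{CS05}. If the wall term vanishes, Savin's theorem extends to the half-space by reflection. As far as we know, it has not been extended to any angle other than $\pi/2$.

In this paper we extend it to all angles in $(0,\pi)$ and to general wall energies (Theorem~\ref{thm. flat}).

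\subsection{Problem formulation}
Let $n\geq2$, $x=(x',x_{n})$ and $\R^{n}_{+}=\{x_{n}>0\}$. We call $\{x_{n}=0\}$ the wall, and we call vectors parallel to it tangential. Centers of balls always satisfy $x_{n}\geq0$, and $B_{R}^{+}(x)=B_{R}(x)\cap\R^{n}_{+}$. For a bounded open set $D\subseteq\R^{n}$, let
\begin{equation*}
E(u;D)=\int_{D\cap\R^{n}_{+}}\Big(\frac{1}{2}|\nabla u|^{2}+W(u)\Big)dx+\int_{D\cap\{x_{n}=0\}}\sigma(u)\,dx'.
\end{equation*}
A bounded function $u$ is a \emph{minimizer} in $D$ if no bounded $H^{1}$ perturbation with compact support in $D$ lowers its energy. Perturbations need not vanish on the wall. An \emph{entire minimizer} is a bounded function which is a minimizer in every ball. Minimizers solve
\begin{equation}\label{eq. main}
\left\{\begin{aligned}
&\Delta u=W'(u)&\mbox{in }&\R^{n}_{+},\\
&\partial_{n}u=\sigma'(u)&\mbox{on }&\{x_{n}=0\}.
\end{aligned}\right.
\end{equation}
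We write
\begin{equation*}
\Phi(s)=\int_{-1}^{s}\sqrt{2W},\qquad c_{W}=\Phi(1),\qquad d_{\pm}(s)=|\Phi(s)-\Phi(\pm1)|.
\end{equation*}
The heteroclinic solution $q$ is given by $q'=\sqrt{2W(q)}$, $q(0)=0$. The phase $\pm1$ pays the energy
\begin{equation*}
m_{\pm}=\inf_{s\in\R}\big(\sigma(s)+d_{\pm}(s)\big)
\end{equation*}
per unit area of wall.

\subsection{Main results}
The following assumptions are in force everywhere below.
\begin{itemize}
\item[(A1)] $W,\sigma\in C^{3}(\R)$, $W(\pm1)=0$, $W''(\pm1)>0$, and $W>0$ in $\R\setminus\{\pm1\}$.
\item[(A2)] The infimum $m_{\pm}$ is attained at exactly one point $s_{\pm}$, and $\sigma+d_{\pm}\geq m_{\pm}+c(s-s_{\pm})^{2}$ near $s_{\pm}$ for some $c>0$.
\item[(A3)] (Partial wetting.) $|m_{+}-m_{-}|<c_{W}$.
\end{itemize}
The cosine of Young's angle is $\beta=(m_{-}-m_{+})/c_{W}\in(-1,1)$. Let
\begin{equation*}
\cY=\big\{\nu=(\sqrt{1-\beta^{2}}\,\vec{e},-\beta):\ \vec{e}\in\R^{n-1},\ |\vec{e}|=1\big\}.
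\end{equation*}
A \emph{wedge} is a set $\{x\cdot\nu>0\}\cap\R^{n}_{+}$ with $\nu\in\cY$.

The pure states are the boundary layers $\varphi_{\pm}=\varphi_{\pm}(x_{n})$, defined by
\begin{equation*}
\varphi_{\pm}'=-d_{\pm}'(\varphi_{\pm}),\qquad\varphi_{\pm}(0)=s_{\pm}.
\end{equation*}
They tend to $\pm1$ exponentially, and $\sup\varphi_{-}<\inf\varphi_{+}$ (Lemma~\ref{lem. layers}). We fix a level $b\in(\sup\varphi_{-},\inf\varphi_{+})$.

\begin{example}
Let $W=\frac{1}{4}(1-s^{2})^{2}$. The cubic wall energy $\sigma=-\frac{\beta}{\sqrt{2}}(s-\frac{s^{3}}{3})$ with $|\beta|<1$ satisfies (A1)-(A3), with $s_{\pm}=\pm1$. For a linear wall energy, inspection of the critical points of $\sigma+d_{\pm}$ shows that (A2) follows from (A3).
\end{example}

We measure flatness by
\begin{equation*}
\cD(x,R,\nu)=R^{-n}\int_{B_{R}^{+}(x)}\big|u(z)-\sgn\big((z-x)\cdot\nu\big)\big|\,dz.
\end{equation*}
A constant is \emph{uniform} if it depends only on $n,W,\sigma,b$ and a bound $K$ for $|u|$ and $|\varphi_{\pm}|$. Set $\alpha=\frac{1}{80n}$. The first result is a Schauder estimate at large scales which holds up to the wall.

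\begin{theorem}\label{thm. Schauder}
There are uniform constants $\eta,C>0$ with the following property. If $u$ is a minimizer in $B_{8R}(x)$, $u(x)=b$, $\nu\in\cY$ and $\cD(x,R,\nu)\leq\eta$, then
\begin{equation*}
\cD(x,r,\nu)\leq C\big(\cD(x,R,\nu)+r^{-\alpha}\big)\quad\mbox{for all }1\leq r\leq R.
\end{equation*}
\end{theorem}

\begin{definition}
An entire minimizer $u$ is \emph{asymptotically flat} with normal $\nu\in\cY$ if $u(R_{k}x)\to\sgn(x\cdot\nu)$ in $L^{1}_{loc}$ along some sequence $R_{k}\to\infty$.
\end{definition}

The second result is the boundary version of Savin's theorem.

\begin{theorem}\label{thm. flat}
There is exactly one entire minimizer $U$ in $\R^{2}_{+}$ with $U(0)=b$ and $\partial_{1}U>0$. It tends to $\varphi_{\pm}$ as $x_{1}\to\pm\infty$. If $n\geq2$ and $u$ is an asymptotically flat entire minimizer in $\R^{n}_{+}$ with normal $\nu=(\sqrt{1-\beta^{2}}\,\vec{e},-\beta)$, then
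\begin{equation}\label{eq. planar}
u(x)=U(x'\cdot\vec{e}+a,x_{n})\quad\mbox{for some }a\in\R.
\end{equation}
\end{theorem}

Let $n_{*}=n_{*}(\beta)$ be the largest integer $k\leq7$ such that, for $2\leq j\leq k$, all nontrivial minimizing capillary cones in $\R^{j}_{+}$ are wedges. By \cite{CEL24}, one has $n_{*}\geq4$ for all $\beta$, $n_{*}\geq5$ for $|\beta|$ close to $1$, and $n_{*}=7$ for $\beta$ close to $0$.

\begin{theorem}\label{thm. De Giorgi}
\textbf{(A)} If $n\leq n_{*}$, the entire minimizers in $\R^{n}_{+}$ are exactly $\varphi_{+}$, $\varphi_{-}$ and the functions \eqref{eq. planar}.

\textbf{(B)} If $n\leq n_{*}+1$, every bounded solution of \eqref{eq. main} with $\partial_{1}u\geq0$ and $u\to\varphi_{\pm}(x_{n})$ pointwise as $x_{1}\to\pm\infty$ has the form \eqref{eq. planar}.
\end{theorem}

Finally, let $\Omega\subseteq\R^{n}$ be a smooth domain with $0\in\partial\Omega$, and consider
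\begin{equation}\label{eq. container}
\int_{\Omega}\Big(\frac{\epsilon}{2}|\nabla u|^{2}+\frac{W(u)}{\epsilon}\Big)+\int_{\partial\Omega}\sigma(u).
\end{equation}
Near $0$ we use Fermi coordinates which are orthonormal at $0$, so that $\Omega=\{x_{n}>0\}$. For a set $F$ we write $\chi_{F}=2\cdot\mathbf{1}_{F}-1$.

\begin{theorem}\label{thm. container}
Let $u_{\epsilon}$ be uniformly bounded minimizers of \eqref{eq. container} in a fixed neighborhood of $0$, with $u_{\epsilon}\to\chi_{F}$ in $L^{1}$ as $\epsilon\to0$. Assume that near $0$ the interface $\Sigma$ of $F$ is a $C^{1}$ hypersurface with boundary which meets $\partial\Omega$ at Young's angle. Assume also that $0\in\partial\Sigma$, and that the inner normal of $F$ at $0$ is $(\sqrt{1-\beta^{2}}\,\vec{e}_{1},-\beta)$.

Then, for small $\epsilon$ and in a neighborhood of $0$ independent of $\epsilon$, the set $\{u_{\epsilon}=b\}$ is a graph $x_{1}=f_{\epsilon}(x_{2},\dots,x_{n})$. The functions $f_{\epsilon}$ are uniformly Lipschitz up to the wall, and the contact lines $\{u_{\epsilon}=b\}\cap\partial\Omega$ converge to $\partial\Sigma$ in $C^{1}$.
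\end{theorem}

\begin{remark}
The dimension enters Theorem~\ref{thm. De Giorgi} only through $n_{*}$, whose value we do not determine. We do not treat complete wetting or volume constraints.
\end{remark}

\subsection{Key ideas}
Savin's proof relies on barriers obtained by bending the one-dimensional profile. At the wall the profile is two-dimensional and not explicit, and its uniqueness is part of the problem. We therefore use no barriers.

First, we give a rate in Modica's theorem. At scale $R$, a minimizer is within a negative power of $R$ of an almost minimizing capillary set. The recovery function is produced by averaging over level sets, so that no regularity of the comparison set is required. The set itself is chosen by penalization, as in Ekeland's principle and in \cite{CL12}.

Second, we transfer the regularity of capillary sets to $u$, scale by scale. This is the scheme of Avellaneda-Lin \cite{AL87}, in the quantitative form of Armstrong-Smart \cite{AS16}. It does not show that the interface is flat. It shows that the interface, seen from any one of its points, leaves a hyperplane of fixed direction at most at the rate $r^{1-\alpha/n}$.

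Third, this growth estimate suffices to start the sliding method of \cite{BHM00,F99} in tangential directions. An estimate which stops at a fixed scale is also combined with sliding in Wang's interior proof \cite{W17}. The uniqueness of $U$ comes from a non-crossing argument in the spirit of Bangert \cite{B89}.

\subsection{Organization of this paper}
The main text proceeds as follows:
\begin{itemize}
\item Section~\ref{sec. basic} recalls facts on minimizers and on capillary sets.
\item Section~\ref{sec. density} proves the density estimates up to the wall.
\item Section~\ref{sec. Schauder} proves Theorem~\ref{thm. Schauder}.
\item Section~\ref{sec. growth} derives the growth estimate and proves Theorem~\ref{thm. flat}.
\item Section~\ref{sec. applications} proves Theorems~\ref{thm. De Giorgi} and~\ref{thm. container}.
\end{itemize}
The computations are collected at the end:
\begin{itemize}
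\item Appendix~\ref{app. ODE} treats the one-dimensional problem.
\item Appendix~\ref{app. comparison} contains two comparison principles.
\item Appendix~\ref{app. Gamma} contains the quantitative form of Modica's theorem.
\end{itemize}

\section{Basic facts on minimizers and capillary sets}\label{sec. basic}
\subsection{Minimizers}
Bounded solutions of \eqref{eq. main} satisfy uniform $C^{2}$ bounds up to the wall, at unit distance from the rest of the boundary of their domain. The difference of two solutions solves a linear Robin problem with bounded coefficients. By the strong maximum principle and Hopf's lemma, \emph{two ordered solutions which touch, in the interior or on the wall, coincide}.

Let $u$ be a minimizer in $B_{2R}(x)$, $R\geq1$. Comparison with a function equal to $1$ in $B_{R-1}(x)$ gives
\begin{equation}\label{eq. energy bound}
\int_{B_{R}^{+}(x)}|\nabla u|^{2}+W(u)\leq CR^{n-1}.
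\end{equation}
Limits of minimizers in $C^{1}_{loc}$ are minimizers. We often use that $W(s)$ is comparable to $\dist(s,\{\pm1\})^{2}$ for $|s|\leq K$.

For Theorem~\ref{thm. container} we also need $g$-minimizers. These minimize the energy computed in a smooth metric $g$ with $|g-\mathrm{Id}|\leq\frac{1}{2}$ and $|Dg|+|D^{2}g|\leq1$. They satisfy \eqref{eq. energy bound} and uniform $C^{1,1/2}$ bounds.

\subsection{Capillary sets}
Let $\zeta\geq0$ be Lipschitz with compact support. For a $BV$ function $0\leq f\leq1$, let
\begin{equation*}
\cP(f;\zeta)=c_{W}\int_{\R^{n}_{+}}\zeta|Df|+\int_{\{x_{n}=0\}}\zeta\big(m_{+}f+m_{-}(1-f)\big),
\end{equation*}
and let $\cP(F;\zeta)=\cP(\mathbf{1}_{F};\zeta)$. By the divergence theorem, $\cP$ equals $c_{W}\int\zeta(|Df|+\beta D_{n}f)$ up to terms continuous in $L^{1}$. Hence it is lower semicontinuous.

A set $F\subseteq\R^{n}_{+}$ is a \emph{$\Lambda$-minimizer} in a ball $B$ if, with $\zeta=1$ on $B$,
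\begin{equation*}
\cP(F;\zeta)\leq\cP(F';\zeta)+\Lambda|F\triangle F'|\quad\mbox{whenever }F\triangle F'\subset\subset B.
\end{equation*}
We use the following results. They are proved in \cite{DM15} at the wall; see \cite{Ma12} for the interior case and \cite{CEL24} for (C4).
\begin{itemize}
\item[(C1)] If $\Lambda_{k}\to0$, a sequence of $\Lambda_{k}$-minimizers has a subsequence converging in $L^{1}_{loc}$ to a $0$-minimizer.
\item[(C2)] There is $\eta_{0}>0$ such that, if $F$ is an $\eta_{0}$-minimizer in $B_{1}(x)$ and $|F\cap B_{1}^{+}(x)|\leq\eta_{0}$, then $|F\cap B_{1/2}^{+}(x)|=0$. The same is true for $\R^{n}_{+}\setminus F$.
\item[(C3)] A $\Lambda$-minimizer in $B_{1}(0)$, with $\Lambda$ small, which is close enough in $L^{1}$ to a wedge with normal $(\sqrt{1-\beta^{2}}\,\vec{e},-\beta)$ is, in a smaller ball of fixed size, an epigraph in the direction $\vec{e}$. The graph has bounded $C^{1,\gamma}$ norm up to the wall, for some fixed $\gamma\in(0,1)$, and satisfies Young's law. In the interior the same holds near any half-space, with the graph taken in the normal direction.
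\item[(C4)] Blow-ups and blow-downs of $0$-minimizers at points of the wall are minimizing cones.
\end{itemize}

\begin{lemma}\label{lem. sets}
There are uniform constants $0<\eta_{1}<r_{0}$ and $C$ with the following property. Let $F$ be a $\Lambda$-minimizer in $B_{1}(x)$ and let $\nu$ be a unit vector. Assume that either $x_{n}\geq1$, or $x_{n}\leq\eta_{1}$ and $\nu\in\cY$. If
\begin{equation*}
\omega:=\Lambda+\int_{B_{1}^{+}(x)}\big|\chi_{F}-\sgn\big((z-x)\cdot\nu\big)\big|\,dz\leq\eta_{1},
\end{equation*}
then $F=\{(z-x)\cdot\nu>\psi(z)\}$ in $B_{r_{0}}^{+}(x)$, where $\|\psi\|_{C^{1,\gamma}}\leq C\omega$. In the second case, $(\nu-\nabla\psi)/|\nu-\nabla\psi|\in\cY$ on the wall.
\end{lemma}
\begin{proof}
Consider the second case, with $\vec{e}=\vec{e}_{1}$. By (C3), we have $F=\{z_{1}>f(z_{2},\dots,z_{n})\}$ near $x$. The first variation gives, in the weak sense,
\begin{equation*}
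\Big|\operatorname{div}\frac{\nabla f}{\sqrt{1+|\nabla f|^{2}}}\Big|\leq\frac{\Lambda}{c_{W}},\qquad\frac{\partial_{n}f}{\sqrt{1+|\nabla f|^{2}}}=\beta\quad\mbox{on }\{z_{n}=0\}.
\end{equation*}
The affine function $f_{0}$ whose graph is $\{(z-x)\cdot\nu=0\}$ satisfies the same boundary condition. Hence $f-f_{0}$ solves a linear equation in divergence form, with $C^{\gamma}$ coefficients, zero conormal data and right-hand side bounded by $C\Lambda$. The linear Schauder estimate \cite{L13} gives $\|f-f_{0}\|_{C^{1,\gamma}}\leq C(\|f-f_{0}\|_{L^{1}}+\Lambda)$ in a smaller ball. Take $\psi=\nu_{1}(f-f_{0})$. The first case is the same, without the boundary condition.
\end{proof}

\section{Density estimates}\label{sec. density}
Here we extend the estimate of Caffarelli-C\'ordoba \cite{CC95} to the wall. The boundary layers play the role of the constants $\pm1$.

\begin{theorem}\label{thm. density}
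There are a uniform constant $c_{0}>0$ and a function $R(\delta)$ with the following property. Let $u$ be a minimizer in $B_{R}(x)$, with $R\geq R(\delta)$. Let $\varphi$ be $\varphi_{+}$ or $\varphi_{-}$, and let $w$ be $(u-\varphi)^{+}$ or $(\varphi-u)^{+}$. If $w(x)\geq\delta$, then $\int_{B_{R}^{+}(x)}w^{2}\geq c_{0}R^{n}$. Moreover,
\begin{equation}\label{eq. density}
|u(x)-\varphi_{\pm}(x_{n})|\geq\delta\quad\Longrightarrow\quad\int_{B_{R}^{+}(x)}|u\mp1|\geq c_{0}R^{n}.
\end{equation}
\end{theorem}
\begin{proof}
By symmetry we may take $\varphi=\varphi_{+}$.

\textbf{Step 1: Coercivity.} Let $|v|\leq K$, let $v-\varphi_{+}$ have bounded support, and set $X=E(v)-E(\varphi_{+})$. Applying Lemma~\ref{lem. ODE}(1) on each vertical half-line gives
\begin{equation*}
\int_{\R^{n}_{+}}|\nabla(v-\varphi_{+})|^{2}+\min\{(v-\varphi_{+})^{2},(v+1)^{2}\}\leq CX.
\end{equation*}
Let $\xi=(\varphi_{+}-v)/(\varphi_{+}+1)$. Since $\inf\varphi_{+}>-1$, the minimum above is comparable to $\min\{\xi^{2},(1-\xi)^{2}\}$. Therefore $f=\min\{(4\xi-1)^{+},1\}$ satisfies $\int|\nabla f|\leq CX$. The Sobolev inequality in $\R^{n}_{+}$ gives $|\{\xi\geq\frac{1}{2}\}|\leq CX^{\frac{n}{n-1}}$. Thus
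\begin{equation}\label{eq. coercive}
\int_{\R^{n}_{+}}(v-\varphi_{+})^{2}\leq C\big(X+X^{\frac{n}{n-1}}\big).
\end{equation}

\textbf{Step 2: Iteration.} Let $M(r)=\int_{B_{r}^{+}(x)}w^{2}$. Apply Lemma~\ref{lem. splitting} to the two solutions $u$ and $\varphi_{+}$, with $\zeta=1$ on $B_{r+2}(x)$ and $\zeta=0$ outside $B_{r+3}(x)$. The bracket containing $u$ is nonnegative by minimality. Estimating the other bracket by \eqref{eq. coercive}, we get
\begin{equation*}
\min\big\{M(r),M(r)^{\frac{n-1}{n}}\big\}\leq C\big(M(r+5)-M(r)\big)\quad\mbox{for }r+5\leq R.
\end{equation*}
The gradient bound gives $M(1)\geq c\delta^{n+2}$. So $M$ grows geometrically until it exceeds $1$, which takes a number of steps depending on $\delta$. After that, $M^{1/n}$ gains a uniform amount at each step. This proves the first claim. Since $w^{2}\leq2K(|u-1|+|\varphi_{+}-1|)$ and $\int_{B_{R}^{+}(x)}|\varphi_{+}-1|\leq CR^{n-1}$, we obtain \eqref{eq. density} after decreasing $c_{0}$.
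\end{proof}

\begin{corollary}\label{cor. between}
Every entire minimizer satisfies $\varphi_{-}\leq u\leq\varphi_{+}$.
\end{corollary}
\begin{proof}
For $w=(u-\varphi_{+})^{+}$ we have $w^{2}\leq CW(u)+2(\varphi_{+}-1)^{2}$. By \eqref{eq. energy bound}, $\int_{B_{R}^{+}(x)}w^{2}\leq CR^{n-1}$. Theorem~\ref{thm. density} then forces $w\equiv0$. The lower bound is symmetric.
\end{proof}

\section{Schauder estimates}\label{sec. Schauder}
\subsection{Approximation by capillary sets}
\begin{lemma}\label{lem. approximation}
Let $u$ be a $g$-minimizer in $B_{8R}(x)$, where $|g-\mathrm{Id}|\leq\kappa$ and $R$ exceeds a uniform constant. Let $\Lambda=R^{-1/80}+\kappa^{1/2}$. Then there is a $(\Lambda/R)$-minimizer $F$ in $B_{R}(x)$ such that
\begin{equation*}
R^{-n}\int_{B_{R}^{+}(x)}|u-\chi_{F}|\leq C\Lambda.
\end{equation*}
\end{lemma}
\begin{proof}
Rescale $B_{R}(x)$ to a ball $B_{1}$ of radius $1$, and put $\epsilon=1/R$. We use the notation $h=\epsilon^{1/10}$, $e_{\epsilon}$, $E_{\epsilon}$ and $\zeta$ of Appendix~\ref{app. Gamma}.

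\textbf{Step 1: Choice of $F$.} By \eqref{eq. energy bound}, Lemma~\ref{lem. lower} applies to $u$ and gives a set $G$. Let $F$ minimize
\begin{equation*}
\cP(F;\zeta)+\Lambda|F\triangle G|
\end{equation*}
among the sets which agree with $G$ outside $B_{1}$. Then $F$ is a $\Lambda$-minimizer in $B_{1}$, and
\begin{equation}\label{eq. penalty}
\Lambda|F\triangle G|\leq\cP(G;\zeta)-\cP(F;\zeta).
\end{equation}
In particular $\cP(F;\zeta)\leq C$. Since $F=G$ outside $B_{1}$, we get $\Per(F;B_{3}^{+})\leq Ch^{-1/2}$. Let $v$ be the function given by Lemma~\ref{lem. upper} for $F$.

\textbf{Step 2: Gluing.} For $s\in(1,2)$, compare $u$ with the function which equals $v$ in $B_{s}$, equals $u$ outside $B_{s+\epsilon}$, and is a linear interpolation in between. In the shell, its bulk energy density is at most
\begin{equation*}
C\big(e_{\epsilon}(u)+e_{\epsilon}(v)+\epsilon^{-1}|u-v|^{2}\big),
\end{equation*}
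and its wall energy density is bounded. We integrate the resulting inequalities over $s$, using $\zeta=\int_{1}^{2}\mathbf{1}_{B_{s}}ds$. Both $E_{\epsilon}(u;\zeta)$ and $E_{\epsilon}(v;\zeta)$ are bounded, so replacing $g$ by the Euclidean metric costs at most $C\kappa$. Hence
\begin{equation*}
E_{\epsilon}(u;\zeta)\leq E_{\epsilon}(v;\zeta)+C\Big(\kappa+\epsilon+\epsilon\int_{B_{5/2}^{+}}e_{\epsilon}(v)+\int_{B_{5/2}^{+}\setminus B_{1}}|u-v|\Big).
\end{equation*}

\textbf{Step 3: Conclusion.} Outside $B_{1}$ we have $|u-v|\leq|u-\chi_{G}|+|v-\chi_{F}|$. Lemmas~\ref{lem. lower} and~\ref{lem. upper} now give
\begin{equation*}
\cP(G;\zeta)\leq E_{\epsilon}(u;\zeta)+Ch^{1/2}\leq\cP(F;\zeta)+C(h^{1/4}+\kappa)\leq\cP(F;\zeta)+C\Lambda^{2}.
\end{equation*}
By \eqref{eq. penalty}, $|F\triangle G|\leq C\Lambda$. Since $\|u-\chi_{G}\|_{L^{1}}\leq C\sqrt{\epsilon}$, the lemma follows.
\end{proof}

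\begin{corollary}\label{cor. blow-down}
Let $u$ be an entire minimizer other than $\varphi_{\pm}$. Then $u(R_{k}\,\cdot)\to\chi_{F}$ in $L^{1}_{loc}$ for some $R_{k}\to\infty$ and some nontrivial minimizing cone $F$. In particular, $u$ is asymptotically flat if $n\leq n_{*}$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem. approximation} and (C1), a sequence of blow-downs converges to $\chi_{F_{0}}$, where $F_{0}$ is a $0$-minimizer in every ball. By (C4) and a diagonal argument, another sequence converges to a minimizing cone. This cone is neither empty nor $\R^{n}_{+}$, by \eqref{eq. density}.
\end{proof}

\subsection{Iteration across scales}
\begin{theorem}\label{thm. Schauder curved}
Given $c_{1},R_{0}>0$, there are $\eta,C>0$ with the following property. Let $u$ be a $g$-minimizer in $B_{8R}(x)$, where $|g-\mathrm{Id}|\leq\kappa r/R$ in $B_{8r}(x)$ for all $r\leq R$. Assume that, for both signs,
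\begin{equation}\label{eq. two sided}
\int_{B_{r}^{+}(x)}|u\mp1|\geq c_{1}r^{n}\quad\mbox{for }R_{0}\leq r\leq R.
\end{equation}
If $\nu\in\cY$ and $\cD(x,R,\nu)+\kappa\leq\eta$, then
\begin{equation*}
\cD(x,r,\nu)\leq C\big(\cD(x,R,\nu)+r^{-\alpha}+\kappa^{\alpha}\big)\quad\mbox{for }1\leq r\leq R.
\end{equation*}
\end{theorem}
\begin{proof}
Put $\mu(r)=r^{-\alpha}+(\kappa r/R)^{\alpha}$.

\textbf{Step 1: One scale.} We claim that there are $\lambda,\eta_{2}\in(0,1)$ as follows. Let $r\leq R$ and $\cD(x,r,\nu_{0})+\mu(r)\leq\eta_{2}$. Assume that either
\begin{equation*}
\mbox{(i) }x_{n}\geq r,\qquad\mbox{or}\qquad\mbox{(ii) }x_{n}\leq\lambda r\mbox{ and }\nu_{0}\in\cY.
\end{equation*}
Then there is a unit vector $\nu'$, which lies in $\cY$ in case (ii), with
\begin{equation}\label{eq. one step}
\begin{aligned}
\cD(x,\lambda r,\nu')&\leq\tfrac{1}{2}\cD(x,r,\nu_{0})+C\mu(r),\\
|\nu'-\nu_{0}|&\leq C\big(\cD(x,r,\nu_{0})+\mu(r)\big).
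\end{aligned}
\end{equation}

To see this, take $F$ and $\Lambda$ from Lemma~\ref{lem. approximation} at radius $r$. Note that $\Lambda^{1/n}\leq\mu(r)$. Rescale $B_{r}(x)$ to radius $1$. If $\lambda\leq\eta_{1}$ and $\eta_{2}$ is small, Lemma~\ref{lem. sets} gives a function $\psi$, with $\omega\leq\cD(x,r,\nu_{0})+C\Lambda$.

The function $\chi_{F}$ is constant in the ball of radius $|\psi(x)|/2$ around $x$. By \eqref{eq. two sided}, either this radius is below $R_{0}/r$, or its $n$-th power is at most $C\Lambda$. In both cases $|\psi(x)|\leq C\mu(r)$.

Let $z_{0}=x$ in case (i) and $z_{0}=(x',0)$ in case (ii). Let $\nu'$ be the direction of $\nu_{0}-\nabla\psi(z_{0})$. In $B_{\lambda}^{+}(x)$ we have
\begin{equation*}
\big|\psi(z)-\nabla\psi(z_{0})\cdot(z-x)\big|\leq|\psi(x)|+C\omega\lambda^{1+\gamma}.
\end{equation*}
Therefore
\begin{equation*}
\cD(x,\lambda r,\nu')\leq C\big(\omega\lambda^{\gamma}+\lambda^{-1}|\psi(x)|+\lambda^{-n}\Lambda\big).
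\end{equation*}
Fixing $\lambda$ with $C\lambda^{\gamma}\leq\frac{1}{2}$ proves \eqref{eq. one step}.

\textbf{Step 2: All scales.} Let $r_{j}=\lambda^{j}R$. Starting from $\nu$, define vectors $\nu_{j}$ by Step 1, and let $\cD_{j}=\cD(x,r_{j},\nu_{j})$. Case (ii) applies first and case (i) afterwards. In between there is at most one index with $\lambda r_{j}<x_{n}<r_{j}$. For that index we set $\nu_{j+1}=\nu_{j}$ and use $\cD_{j+1}\leq\lambda^{-n}\cD_{j}$.

As long as the iteration runs and $r_{j}\geq r$, summing \eqref{eq. one step} gives
\begin{equation*}
|\nu_{j}-\nu|+\sum_{i\leq j}\cD_{i}\leq C\Big(\cD_{0}+\sum_{i\leq j}\mu(r_{i})\Big)\leq C\big(\cD_{0}+r^{-\alpha}+\kappa^{\alpha}\big).
\end{equation*}
If $\eta$ is small and $r$ exceeds a large constant, this preserves the smallness required in Step 1. The theorem follows for such $r$. For bounded $r$ it is trivial, because $\cD\leq C$.
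\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm. Schauder}]
Since $u(x)=b$, \eqref{eq. density} gives \eqref{eq. two sided} with uniform constants. Apply Theorem~\ref{thm. Schauder curved} with $\kappa=0$.
\end{proof}

\section{Growth rate of the interface and planar symmetry}\label{sec. growth}
Let $\delta_{0}$ be the constant of Lemma~\ref{lem. maximum}. For an entire minimizer $u$, define the following subsets of $\overline{\R^{n}_{+}}$:
\begin{equation*}
P_{\pm}=\{|u-\varphi_{\pm}|\leq\delta_{0}\},\qquad\Gamma=\overline{\R^{n}_{+}}\setminus(P_{+}\cup P_{-}).
\end{equation*}
The sets $P_{\pm}$ are closed and disjoint, and $\{u=b\}\subseteq\Gamma$.

\subsection{The growth estimate}
\begin{lemma}\label{lem. growth}
Let $u$ be asymptotically flat with normal $\nu$. If $x\in\Gamma$, $z\in\overline{\R^{n}_{+}}$ and
\begin{equation*}
\pm(z-x)\cdot\nu\geq C\big(1+|z-x|\big)^{1-\alpha/n},
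\end{equation*}
then $z\in P_{\pm}$. The constant $C$ is uniform.
\end{lemma}
\begin{proof}
By \eqref{eq. density}, every $x\in\Gamma$ satisfies \eqref{eq. two sided} with uniform constants. Also $\cD(x,R_{k},\nu)\to0$. Theorem~\ref{thm. Schauder curved} gives $\cD(x,r,\nu)\leq Cr^{-\alpha}$ for all $r\geq1$.

Suppose that $d=(z-x)\cdot\nu\geq R(\delta_{0})$ and $z\notin P_{+}$. Let $r=2|z-x|$. The ball $B_{d}(z)$ lies in $B_{r}(x)$, on the positive side of the hyperplane through $x$ with normal $\nu$. By \eqref{eq. density}, $c_{0}d^{n}\leq Cr^{n-\alpha}$. The other sign is symmetric.
\end{proof}

\subsection{Sliding along the wall}
\begin{lemma}\label{lem. sliding}
Let $u$ be asymptotically flat with normal $\nu=(\sqrt{1-\beta^{2}}\,\vec{e},-\beta)$. Then $u(x)=V(x'\cdot\vec{e},x_{n})$, where $V$ is an asymptotically flat entire minimizer in $\R^{2}_{+}$ with $\partial_{1}V>0$.
\end{lemma}
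\begin{proof}
Fix a tangential unit vector $p$ with $p\cdot\nu>0$, and let $u_{\tau}=u(\cdot+\tau p)$. By Lemma~\ref{lem. growth}, there is $T$ such that
\begin{equation}\label{eq. T}
z\pm sp\in P_{\pm}\quad\mbox{for all }z\in\Gamma\mbox{ and }s\geq T/2.
\end{equation}

\textbf{Step 1: Large translations.} Let $\tau\geq T$. We claim that every $x$ satisfies $x\in P_{-}$ or $x+\tau p\in P_{+}$. Otherwise the segment joining these two points contains some $z\in\Gamma$. One of its endpoints is at distance at least $T/2$ from $z$, which contradicts \eqref{eq. T}.

By Corollary~\ref{cor. between}, at any point where $u>u_{\tau}$, both functions are therefore within $\delta_{0}$ of the same boundary layer. Lemma~\ref{lem. maximum} with $R\to\infty$ gives $u\leq u_{\tau}$.

\textbf{Step 2: Decreasing $\tau$.} Let $\tau_{*}=\inf\{\tau>0:u_{s}\geq u\mbox{ for all }s\geq\tau\}\leq T$, and suppose that $\tau_{*}>0$. Let $N=\{\dist(\cdot,\Gamma)\leq T\}$.

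Assume first that $\inf_{N}(u_{\tau_{*}}-u)>0$. By the gradient bound, $u_{\tau}>u$ on $N$ for all $\tau$ slightly below $\tau_{*}$. If $x\notin N$, the segment from $x$ to $x+\tau p$ avoids $\Gamma$, so it lies in $P_{+}$ or in $P_{-}$. Lemma~\ref{lem. maximum} gives $u\leq u_{\tau}$, contradicting the definition of $\tau_{*}$.

Hence there are $x_{k}\in N$ with $(u_{\tau_{*}}-u)(x_{k})\to0$. Choose $z_{k}\in\Gamma$ with $|z_{k}-x_{k}|\leq T+1$. Along a subsequence, $u(z_{k}+\cdot)$ converges to a solution $\bar{u}$, either in a half-space or in $\R^{n}$. The solutions $\bar{u}$ and $\bar{u}_{\tau_{*}}$ are ordered and touch. So $\bar{u}$ is periodic in the direction $p$. But \eqref{eq. T} gives $\bar{u}(-sp)<b<\bar{u}(sp)$ for all large $s$, a contradiction.

\textbf{Step 3: Conclusion.} Thus $\partial_{p}u\geq0$ for all tangential $p$ with $p\cdot\nu>0$. By continuity, $\partial_{p}u=0$ when $p\cdot\nu=0$. So $u=V(x'\cdot\vec{e},x_{n})$. The strong maximum principle and Hopf's lemma give $\partial_{1}V>0$.

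Finally, suppose that a compactly supported perturbation lowers the energy of $V$. Cut it off at distance $L$ in the remaining $n-2$ variables. This lowers the energy of $u$ by at least $cL^{n-2}-CL^{n-3}$, which is impossible for large $L$. So $V$ is a minimizer.
\end{proof}

\subsection{The planar profile}
\begin{proof}[Proof of Theorem~\ref{thm. flat}]
In Steps 1-3 we take $n=2$ and $\nu=(\sqrt{1-\beta^{2}},-\beta)$.

\textbf{Step 1: Existence.} Let $H$ be the wedge with normal $\nu$. We use the notation of Appendix~\ref{app. Gamma}, with balls centered at $0$. Let
\begin{equation*}
v_{\epsilon}=p\,\varphi_{+}(x_{2}/\epsilon)+(1-p)\,\varphi_{-}(x_{2}/\epsilon),\qquad p=\frac{1+q(x\cdot\nu/\epsilon)}{2}.
\end{equation*}
Since $q$ and $\varphi_{\pm}$ converge exponentially, $v_{\epsilon}$ has locally bounded energy and $E_{\epsilon}(v_{\epsilon};\zeta)\to\cP(H;\zeta)$.

Let $u_{\epsilon}$ minimize $E_{\epsilon}$ among the functions which equal $v_{\epsilon}$ outside $B_{1}$ and lie between the two rescaled layers. The last constraint is harmless. Indeed, the layers are minimizers, and
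\begin{equation}\label{eq. min max}
E(\min\{v,\varphi\})+E(\max\{v,\varphi\})=E(v)+E(\varphi),
\end{equation}
so truncation by them does not increase the energy.

By Lemma~\ref{lem. lower} and lower semicontinuity, a subsequence of $u_{\epsilon}$ converges in $L^{1}$ to some $\chi_{F}$. Here $F=H$ outside $B_{1}$ and $\cP(F;\zeta)\leq\cP(H;\zeta)$. The divergence theorem gives
\begin{equation*}
\cP(F;\zeta)-\cP(H;\zeta)=c_{W}\int_{\R^{2}_{+}}\big(|D\mathbf{1}_{F}|-\nu\cdot D\mathbf{1}_{F}\big).
\end{equation*}
So the inner normal of $F$ is $\nu$ almost everywhere, and $F=H$.

By \eqref{eq. density}, $u_{\epsilon}(\pm\frac{1}{2},0)\to s_{\pm}$. Hence $u_{\epsilon}(y_{\epsilon})=b$ at some point $y_{\epsilon}$ of the wall with $|y_{\epsilon}|\leq\frac{1}{2}$. A subsequence of $u_{\epsilon}(y_{\epsilon}+\epsilon\,\cdot)$ converges to an entire minimizer $U$ with $U(0)=b$. By Corollary~\ref{cor. blow-down} and Lemma~\ref{lem. sliding}, we have $\partial_{1}U>0$, after reflecting $x_{1}$ if necessary.

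\textbf{Step 2: Behavior at infinity.} Let $U$ be any entire minimizer with $\partial_{1}U>0$. By Corollary~\ref{cor. blow-down}, it is asymptotically flat with normal $\nu$. By Lemma~\ref{lem. growth}, for each $t\geq0$ there is a unique $a_{U}(t)$ with $U(a_{U}(t),t)=b$. Moreover, for large $s$, the ball of radius $cs$ around $(a_{U}(t)\pm s,t)$ meets $\R^{2}_{+}$ inside $P_{\pm}$. Lemma~\ref{lem. maximum} gives
\begin{equation}\label{eq. tails}
\varphi_{+}-U\leq Ce^{-c(x_{1}-a_{U}(t))},\quad U-\varphi_{-}\leq Ce^{c(x_{1}-a_{U}(t))}\quad\mbox{if }|x_{2}-t|\leq3.
\end{equation}
In particular $U\to\varphi_{\pm}$ as $x_{1}\to\pm\infty$.

Any limit of $U((a_{U}(t),t)+\cdot)$ as $t\to\infty$ is a solution in $\R^{2}$ which increases from $-1$ to $1$ along the $x_{1}$-axis and is monotone in $x_{1}$. Bounded monotone solutions in $\R^{2}$ are one-dimensional \cite{GG98}. Lemma~\ref{lem. growth} identifies the direction. Therefore, locally uniformly,
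\begin{equation}\label{eq. far field}
U\big((a_{U}(t),t)+x\big)\to q\big(x\cdot\nu+q^{-1}(b)\big)\quad\mbox{as }t\to\infty.
\end{equation}

\textbf{Step 3: Uniqueness.} Let $U$ and $V$ be two such minimizers, with $U(0)=V(0)=b$. After exchanging them if necessary, there are $t_{k}\to\infty$ with
\begin{equation*}
a_{V}(t_{k})-a_{U}(t_{k})\to d\in[0,\infty].
\end{equation*}
Let $w=(V-U)^{+}$, so that $w\leq\min\{V-\varphi_{-},\varphi_{+}-U\}$. Then
\begin{equation*}
\int_{\{|x_{2}-t_{k}|\leq3\}}w^{2}\to0.
\end{equation*}
For $d=\infty$ this follows from \eqref{eq. tails}. For $d<\infty$ it follows from \eqref{eq. far field}, \eqref{eq. tails} and dominated convergence.

Let $\zeta_{k}=(1-\dist(\cdot,Q_{k}))^{+}$, where $Q_{k}=[-S_{k},S_{k}]\times[0,t_{k}]$. By \eqref{eq. tails}, we may choose $S_{k}\to\infty$ so fast that the integral of $w^{2}$ near the vertical sides of $Q_{k}$ tends to $0$. Lemma~\ref{lem. splitting} and the minimality of $V$ give
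\begin{equation*}
E(U+\zeta_{k}w)-E(U)\leq o(1).
\end{equation*}
Let $\phi$ be a bounded $H^{1}$ function with bounded support. For large $k$,
\begin{equation*}
E(U+w+\phi)-E(U+w)=E(U+\zeta_{k}w+\phi)-E(U+\zeta_{k}w)\geq-o(1),
\end{equation*}
by the minimality of $U$. So $U+w=\max\{U,V\}$ is a minimizer, and hence a solution. It touches both $U$ and $V$ from above at the origin. Therefore $U=V$.

\textbf{Step 4: Higher dimensions.} Let $u$ be asymptotically flat, and take $V$ from Lemma~\ref{lem. sliding}. By Steps 2 and 3, $V$ is a tangential translate of $U$. This is \eqref{eq. planar}.
\end{proof}

\section{Classification and boundary regularity}\label{sec. applications}
\subsection{Low dimensions}
\begin{proof}[Proof of Theorem~\ref{thm. De Giorgi}]
The functions listed in (A) are minimizers, by slicing. The converse follows from Corollary~\ref{cor. blow-down} and Theorem~\ref{thm. flat}. We turn to (B).

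\textbf{Step 1: Minimality.} As in \cite{AAC01}, the translates of $u$ form a foliation, and this makes $u$ a minimizer. Here is the argument. We have $\partial_{1}u>0$ and $\varphi_{-}<u<\varphi_{+}$. By \eqref{eq. min max}, there is a minimizer $v$ in $B_{R}(0)$ with $v=u$ outside this ball and $\varphi_{-}\leq v\leq\varphi_{+}$. It is continuous in $\overline{B_{R}^{+}(0)}$, and both inequalities are strict there.

Thus $u(\cdot+\tau\vec{e}_{1})>v$ in $\overline{B_{R}^{+}(0)}$ for large $\tau$. Decrease $\tau$. A first contact with $\tau>0$ cannot occur on $\partial B_{R}$, by strict monotonicity. It cannot occur elsewhere either, since ordered solutions which touch coincide. So $u\geq v$. In the same way $u\leq v$.

\textbf{Step 2: Regularity of the blow-down.} By (A), we may assume that $n=n_{*}+1$, so that $5\leq n\leq8$. Let $F$ be the cone given by Corollary~\ref{cor. blow-down}. At a nonzero point of its interface, every tangent cone splits off a line. The cross-section lies in dimension $n_{*}\leq7$, so the tangent cone is a half-space or a wedge. By (C3) and elliptic regularity, the interface is smooth up to the wall away from $0$.

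\textbf{Step 3: Flatness of the blow-down.} Let $\Sigma$ be a component of the interface minus the origin, and let $\nu$ be the inner normal of $F$. Tangential translations preserve the problem. So $\nu_{1}$ and $\nu_{2}$ are Jacobi fields on $\Sigma$ which satisfy the same Robin condition, namely the linearization of Young's law (see \cite{RS97}).

Since $\partial_{1}u\geq0$, we have $\nu_{1}\geq0$. Either $\nu_{1}\equiv0$, or $\nu_{1}>0$ up to the wall. In the second case, $\nu_{2}/\nu_{1}$ is homogeneous of degree zero and solves
\begin{equation*}
\operatorname{div}_{\Sigma}\big(\nu_{1}^{2}\nabla_{\Sigma}(\nu_{2}/\nu_{1})\big)=0
\end{equation*}
with the Neumann condition. It attains its maximum, so it is constant.

In both cases, $p\cdot\nu\equiv0$ on $\Sigma$ for some tangential vector $p\neq0$. So the cone $\overline{\Sigma}$ is invariant under translations along $p$. It therefore equals its tangent cone at $p$, which is a half-hyperplane with edge in the wall. Since $n\geq4$, the edges of two such half-hyperplanes meet away from $0$. Hence there is only one component, and $F$ is a wedge. Theorem~\ref{thm. flat} completes the proof.
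\end{proof}

\subsection{Curved containers}
\begin{proof}[Proof of Theorem~\ref{thm. container}]
Let $\epsilon_{k}\to0$, and let $x_{k}$ be points near $0$ with $u_{\epsilon_{k}}(x_{k})=b$ and $x_{k}\to x_{*}$. Dilate by $1/\epsilon_{k}$. Then change the tangential coordinates linearly, so that the metric is Euclidean at the image $y_{k}$ of $x_{k}$. We obtain $g_{k}$-minimizers $v_{k}$, with $|g_{k}-\mathrm{Id}|\leq C\epsilon_{k}r$ in $B_{8r}(y_{k})$. Along a subsequence, $v_{k}(y_{k}+\cdot)$ converges in $C^{1}_{loc}$ to an entire minimizer $\bar{v}$, in a half-space or in $\R^{n}$, with $\bar{v}(0)=b$.

\textbf{Step 1: Both phases are present.} We claim that there are $c_{1},R_{0},\rho_{1}>0$ such that, for large $k$, $v_{k}$ satisfies \eqref{eq. two sided} at $y_{k}$ with $R=\rho_{1}/\epsilon_{k}$.

Take $c_{1}=\frac{1}{2}\min\{c_{0},\eta_{0}\}$, then $R_{0}$ large and $\rho_{1}$ small. Suppose that $\int_{B_{r}^{+}(y_{k})}|v_{k}-1|<c_{1}r^{n}$ for some $r$ in this range. By (C2), the set given by Lemma~\ref{lem. approximation} contains $B_{r/2}^{+}(y_{k})$. So
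\begin{equation*}
\int_{B_{r/2}^{+}(y_{k})}|v_{k}-1|\leq C\Lambda r^{n}<c_{1}(r/2)^{n}.
\end{equation*}
Repeating this, we reach a radius in $[R_{0}/2,R_{0}]$. For large $k$ this contradicts \eqref{eq. density} for $\bar{v}$. (That estimate is local, so it also applies to minimizers in $\R^{n}$.) The other sign is symmetric.

In particular, $x_{*}\in\Sigma$.

\textbf{Step 2: The limit profile.} Assume that $x_{*}\in\partial\Omega$. Let $\nu_{*}=(\sqrt{1-\beta^{2}}\,\vec{e}_{*},-\beta)$ be the inner normal of $F$ at $x_{*}$, in the normalized coordinates. Since $\Sigma$ is $C^{1}$,
\begin{equation*}
\lim_{\rho\to0}\limsup_{k\to\infty}\cD(y_{k},\rho/\epsilon_{k},\nu_{*})=0.
\end{equation*}
Apply Theorem~\ref{thm. Schauder curved} with $R=\rho/\epsilon_{k}$ and $\kappa=C\rho$. Let $k\to\infty$, and then $\rho\to0$. We find that the flatness of $\bar{v}$ at radius $r$, with respect to $\nu_{*}$, is at most $Cr^{-\alpha}$.

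If $\bar{v}$ lives in a half-space, it is a translate of $U(x'\cdot\vec{e}_{*},x_{n})$, by Theorem~\ref{thm. flat}. If it lives in $\R^{n}$, then $|\bar{v}|\leq1$, as in Corollary~\ref{cor. between}. In that case $\bar{v}$ is a translate of $q(x\cdot\nu_{*})$, by Savin's theorem \cite{S09}.

\textbf{Step 3: Conclusion.} We apply Step 2 to sequences with $x_{*}=0$. Then $\partial_{1}\bar{v}(0)>0$ in all cases. Arguing by contradiction, we obtain $\rho,c>0$ such that, for small $\epsilon$,
\begin{equation*}
\epsilon\,\partial_{1}u_{\epsilon}\geq c\quad\mbox{on }\{u_{\epsilon}=b\}\cap\overline{B_{\rho}^{+}(0)}.
\end{equation*}
Take a small cylinder in the $x_{1}$-direction whose two ends do not meet $\Sigma$. By Step 1 and the $L^{1}$ convergence, $u_{\epsilon}<b$ on one end and $u_{\epsilon}>b$ on the other. So each segment in the $x_{1}$-direction meets $\{u_{\epsilon}=b\}$ exactly once. Since $\epsilon|\nabla u_{\epsilon}|\leq C$, the resulting graphs are uniformly Lipschitz. They converge uniformly to $\Sigma$, by Step 1.

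Finally, let $x_{k}\in\partial\Omega$. By Step 2, the direction of the tangential gradient of $u_{\epsilon_{k}}$ at $x_{k}$ converges to the normal of $\partial\Sigma$ in $\partial\Omega$ at $x_{*}$. This is the $C^{1}$ convergence of the contact lines.
\end{proof}

\appendix
\section{ODE analysis}\label{app. ODE}
\begin{lemma}\label{lem. layers}
One has $\max\{-1,s_{-}\}<\min\{1,s_{+}\}$. The functions $\varphi_{\pm}$ solve \eqref{eq. main} and converge monotonically and exponentially to $\pm1$.
\end{lemma}
\begin{proof}
The function $k=d_{-}-d_{+}$ equals $-c_{W}$ on $(-\infty,-1]$ and $c_{W}$ on $[1,\infty)$. In between, $k'=2\sqrt{2W}>0$. By the definition of $m_{\pm}$,
\begin{equation*}
k(s_{-})\leq m_{-}-m_{+}\leq k(s_{+}).
\end{equation*}
By (A3), $s_{-}\leq s_{*}\leq s_{+}$ for some $s_{*}\in(-1,1)$. If $s_{-}=s_{+}$, then $s_{*}$ is a critical point of both $\sigma+d_{\pm}$. This contradicts $k'(s_{*})>0$, and proves the inequality.

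The function $d_{\pm}'=\sgn(s\mp1)\sqrt{2W}$ is locally Lipschitz. It is $C^{1}$ near $\pm1$, with $d_{\pm}''(\pm1)>0$. This gives the convergence. Finally, $\varphi_{\pm}''=W'(\varphi_{\pm})$ and $\varphi_{\pm}'(0)=-d_{\pm}'(s_{\pm})=\sigma'(s_{\pm})$.
\end{proof}

For $v\in1+H^{1}(0,\infty)$, completing the square gives
\begin{equation}\label{eq. square}
\begin{aligned}
I(v)&:=\sigma(v(0))+\int_{0}^{\infty}\Big(\frac{1}{2}|v'|^{2}+W(v)\Big)-m_{+}\\
&=\big[(\sigma+d_{+})(v(0))-m_{+}\big]+\frac{1}{2}\int_{0}^{\infty}\big(v'+d_{+}'(v)\big)^{2}.
\end{aligned}
\end{equation}
So $I\geq0=I(\varphi_{+})$. By slicing, $\varphi_{+}$ is an entire minimizer in every dimension. This remark and the next lemma have symmetric versions for $\varphi_{-}$.

\begin{lemma}\label{lem. ODE}
\begin{itemize}
\item[(1)] If $|v|\leq K$ and $z=v-\varphi_{+}\in H^{1}(0,\infty)$, then
\begin{equation*}
\int_{0}^{\infty}|z'|^{2}+\min\{z^{2},(v+1)^{2}\}\leq CI(v).
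\end{equation*}
\item[(2)] For all $z\in H^{1}(0,\infty)$,
\begin{equation*}
\sigma''(s_{+})z(0)^{2}+\int_{0}^{\infty}|z'|^{2}+W''(\varphi_{+})z^{2}\geq c\|z\|_{H^{1}}^{2}.
\end{equation*}
\end{itemize}
\end{lemma}
\begin{proof}
Let $|v|\leq K+1$ and $f=v'+d_{+}'(v)$. By (A2) and \eqref{eq. square}, we have $z(0)^{2}+\|f\|_{L^{2}}^{2}\leq CI(v)$. Also $z'+az=f$, where $a$ is a bounded difference quotient of $d_{+}'$. There are $T,\delta,c>0$ such that $a(t)\geq c$ whenever $t\geq T$ and $|z(t)|\leq\delta$.

Variation of constants gives $|z|\leq C\sqrt{I(v)}$, as long as $|z|\leq\delta$. If $I(v)$ is below a small constant $c_{2}$, this bound therefore holds on the whole half-line. The same formula then gives
\begin{equation}\label{eq. small I}
\|z\|_{H^{1}}^{2}\leq CI(v)\quad\mbox{if }I(v)\leq c_{2}.
\end{equation}
If $I(v)\geq c_{2}$, the left-hand side of (1) is at most
\begin{equation*}
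C+C\int_{0}^{\infty}\big(|v'|^{2}+W(v)\big)\leq C\big(1+I(v)\big)\leq CI(v).
\end{equation*}
This proves (1). For (2), apply \eqref{eq. small I} to $\varphi_{+}+\tau z$, divide by $\tau^{2}$, and let $\tau\to0$.
\end{proof}

\section{Comparison principles}\label{app. comparison}
In this appendix, $u$ and $v$ solve \eqref{eq. main} in the region under consideration, $|u|,|v|\leq K$, and $w=(u-v)^{+}$. Let $\xi$ be Lipschitz with compact support. Testing the difference of the two equations with $\xi^{2}w$ gives
\begin{equation}\label{eq. test}
\int_{\R^{n}_{+}}|\nabla(\xi w)|^{2}+A(\xi w)^{2}+\int_{\{x_{n}=0\}}B(\xi w)^{2}=\int_{\R^{n}_{+}}|\nabla\xi|^{2}w^{2}.
\end{equation}
Here $A$ and $B$ are the difference quotients of $W'$ and $\sigma'$ between $u$ and $v$.

\begin{lemma}\label{lem. splitting}
Let $0\leq\zeta\leq1$ have compact support, with $|\nabla\zeta|\leq1$. Let $N$ be the $2$-neighborhood of $\{0<\zeta<1\}\cap\R^{n}_{+}$ in $\R^{n}_{+}$. Then
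\begin{equation*}
\big[E(v+\zeta w)-E(v)\big]+\big[E(u-\zeta w)-E(u)\big]\leq C\int_{N}w^{2}.
\end{equation*}
\end{lemma}
\begin{proof}
Where $w=0$ or $\zeta\in\{0,1\}$, the pair $\{v+\zeta w,u-\zeta w\}$ equals $\{u,v\}$, and the integrands cancel. Elsewhere the gradient terms add up to $|\nabla(\zeta w)|^{2}-\nabla w\cdot\nabla(\zeta w)$. The terms in $W$ and $\sigma$ are second differences, of size $O(w^{2})$.

It remains to bound $\int|\nabla w|^{2}$ and the wall integral of $w^{2}$ over $\{0<\zeta<1\}$. This follows from \eqref{eq. test} and the trace inequality, with $\xi=1$ on that set and $\xi=0$ in $\R^{n}_{+}\setminus N$.
\end{proof}

\begin{lemma}\label{lem. maximum}
There is a uniform $\delta_{0}>0$, with $\sup\varphi_{-}+\delta_{0}<b<\inf\varphi_{+}-\delta_{0}$, which has the following property. Assume that at each point of $\{u>v\}\cap B_{R}^{+}(x)$, the values of $u$ and $v$ are both within $\delta_{0}$ of $\varphi_{+}$, or both within $\delta_{0}$ of $\varphi_{-}$. Then $w(x)\leq Ce^{-cR}$.
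\end{lemma}
\begin{proof}
The two alternatives split $\{u>v\}$ into two disjoint open sets. Accordingly $w=w_{+}+w_{-}$, and \eqref{eq. test} holds for each of $w_{\pm}$. Where $w_{\pm}>0$, we have $|A-W''(\varphi_{\pm})|\leq C\delta_{0}$, and on the wall $|B-\sigma''(s_{\pm})|\leq C\delta_{0}$. For small $\delta_{0}$, Lemma~\ref{lem. ODE}(2) gives
\begin{equation*}
\int\xi^{2}w^{2}\leq C\int|\nabla\xi|^{2}w^{2}.
\end{equation*}
Take $\xi(z)=e^{-c|z-x|}\min\{1,(R-1-|z-x|)^{+}\}$, with $c$ small. For $R\geq3$ we obtain $\int_{B_{1}^{+}(x)}w^{2}\leq CR^{n}e^{-2cR}$. The gradient bound turns this into the pointwise estimate.
\end{proof}

\section{Quantitative convergence to the capillary energy}\label{app. Gamma}
All balls in this appendix have the same center $x_{0}\in\overline{\R^{n}_{+}}$. Let $\epsilon$ be small, $h=\epsilon^{1/10}$ and $\zeta=\min\{1,(2-|x-x_{0}|)^{+}\}$. Put
\begin{equation*}
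e_{\epsilon}(u)=\frac{\epsilon}{2}|\nabla u|^{2}+\frac{W(u)}{\epsilon},\qquad E_{\epsilon}(u;\zeta)=\int_{\R^{n}_{+}}\zeta e_{\epsilon}(u)+\int_{\{x_{n}=0\}}\zeta\sigma(u).
\end{equation*}

\subsection{The lower bound}
\begin{lemma}\label{lem. lower}
Let $|u|\leq K$ and $\int_{B_{4}^{+}}e_{\epsilon}(u)\leq C$. Then there is a set $G\subseteq B_{3}^{+}$ such that
\begin{gather*}
\cP(G;\zeta)\leq E_{\epsilon}(u;\zeta)+Ch^{1/2},\\
\Per(G;B_{3}^{+})\leq Ch^{-1/2},\qquad\|u-\chi_{G}\|_{L^{1}(B_{3}^{+})}\leq C\sqrt{\epsilon}.
\end{gather*}
\end{lemma}
\begin{proof}
Since $\int_{B_{4}^{+}}W(u)\leq C\epsilon$, there is $l\in(\sqrt{\epsilon},2\sqrt{\epsilon})$ with $\int_{B_{4}\cap\{x_{n}=l\}}W(u)\leq C\sqrt{\epsilon}$. Let $\bar{u}$ be the truncation of $u$ to $[-1,1]$, and let
\begin{equation*}
f(x)=c_{W}^{-1}\Phi\big(\bar{u}(x',x_{n}+l)\big).
\end{equation*}
We have $|\nabla\Phi(\bar{u})|\leq|\nabla\Phi(u)|\leq e_{\epsilon}(u)$. Write $s=u(x',l)$, and choose the sign of the well nearest to $s$. Then
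\begin{align*}
\sigma(u(x',0))+\int_{0}^{l}e_{\epsilon}(u)\,dx_{n}&\geq m_{\pm}-d_{\pm}(s)\\
&\geq m_{+}f(x',0)+m_{-}\big(1-f(x',0)\big)-CW(s).
\end{align*}
Since $\zeta$ changes by at most $l$ under the vertical shift, we conclude that
\begin{equation*}
\cP(f;\zeta)\leq E_{\epsilon}(u;\zeta)+C\sqrt{\epsilon}.
\end{equation*}
On $B_{3}^{+}$, the energy bound also gives
\begin{equation*}
\int|\nabla f|\leq C,\qquad\int f(1-f)\leq C\epsilon,\qquad\int|2f-1-u|\leq C\sqrt{\epsilon}.
\end{equation*}
Now use the coarea formula and the identity $\int_{0}^{1}|\mathbf{1}_{\{f>t\}}-f|\,dt=2f(1-f)$. For some $t\in(0,1)$, the set $G=\{f>t\}$ satisfies
\begin{equation*}
\cP(G;\zeta)+h^{1/2}\Per(G;B_{3}^{+})+\epsilon^{-1/2}\|\mathbf{1}_{G}-f\|_{L^{1}(B_{3}^{+})}\leq E_{\epsilon}(u;\zeta)+Ch^{1/2}.
\end{equation*}
Since $\cP(G;\zeta)\geq-C$ and $E_{\epsilon}(u;\zeta)\leq C$, all three claims follow.
\end{proof}

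\subsection{The upper bound}
\begin{lemma}\label{lem. upper}
Let $\Per(F;B_{3}^{+})\leq L$, where $L\geq1$. Then there is a Lipschitz function $v$ on $B_{5/2}^{+}$, with $|v|\leq K$, such that
\begin{equation*}
E_{\epsilon}(v;\zeta)+h^{-1/4}\int_{B_{5/2}^{+}}\big(|v-\chi_{F}|+\epsilon\,e_{\epsilon}(v)\big)\leq\cP(F;\zeta)+Ch^{3/4}L.
\end{equation*}
\end{lemma}
\begin{proof}
Let $l=h^{2}$.

\textbf{Step 1: Smoothing.} Mollify $\mathbf{1}_{F}$ in the tangential variables at scale $h$, and call the result $f_{1}$. Let $f_{2}(x)=f_{1}(x',(x_{n}-2l)^{+})$, where the value at height $0$ is the trace. Let $f$ be the mollification of $f_{2}$ in all variables at scale $l$. Then $0\leq f\leq1$, $f$ does not depend on $x_{n}$ for $x_{n}\leq l$, and
\begin{equation*}
|\nabla_{x'}f|\leq C/h,\qquad|\nabla f|\leq C/l,\qquad|D^{2}f|\leq C/l^{2}.
\end{equation*}
The inserted slab adds at most $Cl/h=Ch$ to the total variation. Since $\zeta$ is Lipschitz,
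\begin{equation}\label{eq. smoothing}
\begin{gathered}
\cP(f;\zeta)\leq\cP(F;\zeta)+ChL,\\
\int_{B_{5/2}^{+}}|\nabla f|\leq CL,\qquad\int_{B_{5/2}^{+}}|f-\mathbf{1}_{F}|\leq ChL.
\end{gathered}
\end{equation}

\textbf{Step 2: A family of competitors.} Let $a=|\nabla f|+h$. For $t\in(0,1)$, set
\begin{equation*}
s=\frac{f-t}{\epsilon a},\qquad p=\frac{1+q(s)}{2},\qquad v_{t}=p\,\varphi_{+}\Big(\frac{x_{n}}{\epsilon}\Big)+(1-p)\,\varphi_{-}\Big(\frac{x_{n}}{\epsilon}\Big).
\end{equation*}
Since $\epsilon|\nabla a|/a\leq C\epsilon/(hl^{2})=Ch^{5}$, we have $\epsilon|\nabla s|\leq1+Ch^{5}|s|$. At a fixed point $x$, any function $Q\geq0$ satisfies
\begin{equation}\label{eq. average}
\int_{0}^{1}Q(s)\,dt\leq\epsilon a\int_{\R}Q.
\end{equation}
In particular,
\begin{equation}\label{eq. p average}
\int_{0}^{1}\Big(|p-\mathbf{1}_{\{t<f\}}|+p(1-p)\Big)dt\leq C\epsilon a.
\end{equation}

\textbf{Step 3: Above the slab.} For $x_{n}\geq l$, the function $v_{t}-q(s)$ and its gradient are $O(\epsilon^{-1}e^{-cl/\epsilon})$. We have $2W(q)=(q')^{2}$ and $\int_{\R}(q')^{2}=c_{W}$. So \eqref{eq. average} gives
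\begin{equation*}
\int_{0}^{1}e_{\epsilon}(v_{t})\,dt\leq a\int_{\R}q'(s)^{2}(1+Ch^{5}|s|)^{2}ds+Ch\leq(c_{W}+Ch)|\nabla f|+Ch.
\end{equation*}

\textbf{Step 4: Inside the slab.} For $x_{n}<l$, the function $p$ does not depend on $x_{n}$, and $a\leq C/h$. Consider the vertical energy
\begin{equation*}
\sigma(v_{t}(x',0))+\int_{0}^{l}\Big(\frac{\epsilon}{2}|\partial_{n}v_{t}|^{2}+\frac{W(v_{t})}{\epsilon}\Big)dx_{n}.
\end{equation*}
As a function of $p\in[0,1]$, it has Lipschitz constant at most $Cl/\epsilon$. It is at most $m_{+}$ at $p=1$ and at most $m_{-}$ at $p=0$. Hence it is bounded by
\begin{equation*}
m_{+}p+m_{-}(1-p)+C\frac{l}{\epsilon}\,p(1-p).
\end{equation*}
The tangential gradient contributes at most $C\frac{l}{\epsilon}q'(s)^{2}(1+|s|)^{2}$. Since $la\leq Ch$, \eqref{eq. average} and \eqref{eq. p average} give
\begin{equation*}
\int_{0}^{1}\Big(\sigma(v_{t}(x',0))+\int_{0}^{l}e_{\epsilon}(v_{t})\,dx_{n}\Big)dt\leq m_{+}f+m_{-}(1-f)+Ch.
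\end{equation*}

\textbf{Step 5: Choice of $t$.} The weight $\zeta$ varies by at most $l$ across the slab. Steps 3 and 4, together with \eqref{eq. smoothing}, therefore give
\begin{equation*}
\int_{0}^{1}E_{\epsilon}(v_{t};\zeta)\,dt\leq\cP(F;\zeta)+ChL,\qquad\int_{0}^{1}\int_{B_{5/2}^{+}}e_{\epsilon}(v_{t})\,dx\,dt\leq CL.
\end{equation*}
Moreover, $\int_{0}^{1}|\mathbf{1}_{\{t<f\}}-\mathbf{1}_{F}|\,dt=|f-\mathbf{1}_{F}|$. So \eqref{eq. smoothing} and \eqref{eq. p average} give
\begin{equation*}
\int_{0}^{1}\int_{B_{5/2}^{+}}|v_{t}-\chi_{F}|\,dx\,dt\leq ChL.
\end{equation*}
Thus the desired inequality holds on average over $t$. Hence it holds for some $v=v_{t}$.
\end{proof}

\end{document}
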